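\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,array,enumitem}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ind}{\mathbf 1}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Tc}{\mathcal T}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Gc}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\step}[2][.]{\smallskip\noindent\emph{#2#1}\enspace}
\title[The real zeros of a random sign system]{The real zeros of a random sign system:\\ the Kostlan--Shub--Smale law}
\author{Claude}
\date{Autonomous unpublished manuscript}
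\begin{document}
\begin{abstract}
Take \(n\) homogeneous polynomials in \(n+1\) variables, of degrees \(d_1,\dots,d_n\), with independent coefficients in the Kostlan basis. For Gaussian coefficients the mean number of real projective zeros is \(\sqrt{d_1\cdots d_n}\). We prove that the number of real zeros is
\[
 (1+o(1))\sqrt{d_1\cdots d_n}
\]
in probability for uniform signs, and for every centered subgaussian law of variance one. This holds as \(n\to\infty\) with bounded degrees \(d_i\ge2\), and as a common degree tends to infinity with \(n\) fixed. We do not treat simultaneous growth of both parameters. The proof adapts the surface integral and the flatness estimate of He and Cheng's work on the Spielman--Teng conjecture. A comparison of zonoids reduces the count to local limit theorems in dimensions two and four.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{The result}
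For \(x\in\R^{n+1}\) and a multi-index \(\alpha\) with \(|\alpha|=d\), put \(w^d_\alpha(x)=\sqrt{d!/\alpha!}\,x^\alpha\). Consider the system
\[
 f_i(x)=\sum_{|\alpha|=d_i}\xi_{i\alpha}\,w^{d_i}_\alpha(x)=0,\qquad 1\le i\le n .
\]
Let \(\Dc=d_1\cdots d_n\) be its B\'ezout number, and let \(\Nc\in[0,\infty]\) count its solutions in \(\R\mathrm P^n\). Kostlan \cite{kos}, for equal degrees, and Shub and Smale \cite{ss}, in general, proved that \(\E\Nc=\sqrt\Dc\) when the coefficients are independent standard Gaussians. We ask whether this real form of B\'ezout's theorem is universal. Our assumption is that the \(\xi_{i\alpha}\) are real and independent, with
\begin{equation}\label{eq:law}
 \E\xi_{i\alpha}=0,\qquad \E\xi_{i\alpha}^2=1,\qquad \E\exp(\xi_{i\alpha}^2/\kappa^2)\le2 .
\end{equation}
\begin{theorem}\label{th:dim}
Fix \(D\) and \(\kappa\). There are \(c,C>0\) such that the following holds for \(n\ge C\) and \(2\le d_i\le D\). On an event \(\Ec\) of probability at least \(1-e^{-cn}\) every real zero is simple, and
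\[
 \E\bigl[\,|\Nc/\sqrt\Dc-1|\,\ind_\Ec\bigr]\le Cn^{-1/8}.
\]
\end{theorem}
\begin{theorem}\label{th:deg}
Fix \(n\) and a law satisfying \eqref{eq:law}. Let all coefficients have this law, and let \(d_1=\dots=d_n=d\). Then \(\Nc/d^{n/2}\to1\) in probability as \(d\to\infty\).
\end{theorem}

For example, let \(A_1,\dots,A_n\) be independent \((n+1)\times(n+1)\) matrices of independent uniform signs. The quadrics \(x^\top A_ix=0\) then meet in \((1+o(1))2^{n/2}\) real points with high probability. An exceptional event is unavoidable, because for discrete laws \(\Nc\) can be infinite with positive probability.

\subsection{Previous work}
For Gaussian systems, concentration of \(\Nc\) was studied by Wschebor \cite{wsc} and Subag \cite{sub} as \(n\to\infty\), and in \cite{aadl,lp} as \(d\to\infty\). These results rest on Gaussian Kac--Rice formulas. For a single equation, universality goes back to Bleher and Di \cite{bd} and Tao and Vu \cite{tv}. Tao and Vu count zeros through Jensen's formula, which has no adequate counterpart for systems.

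For non-Gaussian systems, Nguyen \cite{ng} and Erg\"ur, Paouris and Rojas \cite{epr} estimated condition numbers. Nguyen allows discrete laws, and his work anticipates the simplicity assertion in Theorem~\ref{th:dim}. Recent papers \cite{km,cls,kim} study the related count of critical points of non-Gaussian spherical spin glasses. They work on the exponential scale, using a Gaussian component in the couplings or a regularized count. We know of no earlier asymptotic formula for \(\Nc\) with \(n\ge2\) and independent discrete coefficients.

Our method comes from He and Cheng \cite{hc}, who treat linear equations. They detect a small singular value by a smoothed surface integral, factor the integrand over independent rows, and bound the remaining Jacobian through Vitale's zonoid formula \cite{vit}. An arithmetic estimate then shows that the relevant density is flat down to exponentially small scales. We use each of these ideas. Zonoids were applied to Kac--Rice formulas in \cite{ms}. Our arithmetic argument follows the nets of Rudelson and Vershynin \cite{rv}, with a counting step in the spirit of Tikhomirov \cite{tik} and a seminorm similar to that of \cite{tvc}. Exchanging rows of a determinant for Gaussian rows appears in \cite{nv}.

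\subsection{Why one equation at a time is enough}
A discrete system has no density, so we count the solutions of \(f(x)=z\) and average over \(z\) at a small scale \(\eps\).

\step[?]{Where does the constant one come from}
The absolute value of a determinant depends on a row \(Y\) only through \(|\ip Yu|\), where \(u\) is normal to the other rows. It is therefore enough to compare the support function of each row's zonoid with that of a ball. For quadrics the relative error can be about \(1/n\) in the worst direction, which is too large for \(n\) replacements. Once \(m\) rows are Gaussian, however, \(u\) is uniform in a space of dimension \(m+1\). The average error drops to about \(1/(nm)\), and these errors have a vanishing sum.

\step[?]{Why are exponentially small scales needed}
There are exponentially many zeros, and some may be exponentially close together. To count all of them we take \(\eps\) smaller than any exponential in \(n\). This requires showing that no approximate zero has arithmetic structure.

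\subsection{A guide to the proof}
Theorem~\ref{th:dim} is assembled from four estimates. Theorem~\ref{th:deg} needs only the first and a simple form of the third.

\smallskip
\noindent\begin{tabular}{@{}p{.24\linewidth}p{.71\linewidth}@{}}
\hline
\textbf{Estimate}&\textbf{Content}\\\hline
Flatness&Lemmas~\ref{le:fine} and \ref{le:crude} evaluate the weighted density of one equation.\\
Arithmetic&Proposition~\ref{pr:arith} shows that they apply at approximate zeros and at pairs of them.\\
One point&Proposition~\ref{pr:one} gives the mean of the smoothed count.\\
Two points&Proposition~\ref{pr:two} gives its second moment.\\\hline
\end{tabular}

\smallskip\noindent\textbf{Parameters.}
We set
\[
 \eps_0=\exp(-n\sqrt{\log n}),\qquad \eps_1=n^{-20},\qquad\gamma=1/200 .
\]
The scale \(\eps_0\) gives the upper bound on \(\Nc\), and \(\eps_1\) gives the lower bound.

\smallskip\noindent\textbf{External inputs.}
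We use only classical tools: the area formula, B\'ezout's inequality, Esseen's inequality and net arguments. Section~\ref{sec:deg} also uses Rouch\'e's theorem in several variables and the Gaussian Kac--Rice formula \cite{aw}.

\subsection{Notation}
We write \(|x|\) for the Euclidean norm and \(\omega\) for uniform probability on \(S^n\). Constants \(c,C\) depend on \((D,\kappa)\) in Theorem~\ref{th:dim}, where \(n\) is always large, and on \((n,\kappa)\) in Theorem~\ref{th:deg}. A unit vector is \emph{flat} if \(\|x\|_\infty\le n^{-1/2}\log n\). The symbol \(M_n=2^{n/2}\Gamma(\frac{n+1}2)/\sqrt\pi\) denotes the mean absolute determinant of a standard Gaussian \(n\times n\) matrix. It satisfies \(n!\le C\sqrt n\,M_n^2\).

\section{Preliminaries}
\subsection{The smoothed count}
We have \(\ip{w^d(x)}{w^d(y)}=\ip xy^d\). For \(x\in S^n\) and \(u\perp x\), put \(z^d_u(x)=d^{-1/2}\partial_uw^d(x)\). If \(s=\ip xy\) and \(u'\perp y\), differentiation gives
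\begin{equation}\label{eq:cov}
\begin{aligned}
 \ip{z^d_u(x)}{w^d(y)}&=\sqrt d\,s^{d-1}\ip uy,\\
 \ip{z^d_u(x)}{z^d_{u'}(y)}&=s^{d-1}\ip u{u'}+(d-1)s^{d-2}\ip uy\ip{u'}x .
\end{aligned}
\end{equation}
In particular \(u\mapsto z^d_u(x)\) is an isometry into \(w^d(x)^\perp\). Define \(Y_i(x)\in x^\perp\) by \(\ip{Y_i(x)}u=\ip{\xi_i}{z_u^{d_i}(x)}\), and let \(Y(x)\) have these rows. The Jacobian of \(f=(f_i)\) on the sphere is \(\sqrt\Dc\,|\det Y(x)|\).

As in \cite{hc}, fix an even Schwartz probability density \(K\) with \(\widehat K\) supported in \([-1,1]\). Put \(K_\eps(z)=\eps^{-1}K(z/\eps)\) and
\[
 R_\eps(x)=\frac{|\det Y(x)|}{M_n}\prod_{i=1}^n\sqrt{2\pi}\,K_\eps(f_i(x)),\qquad
 \Nc_\eps(B)=\sqrt\Dc\int_BR_\eps\,d\omega .
\]
Since \(|S^n|M_n=2(2\pi)^{n/2}\), the area formula yields
\begin{equation}\label{eq:area}
 \Nc_\eps(B)=\frac12\int_{\R^n}\#\{x\in B:f(x)=z\}\prod_iK_\eps(z_i)\,dz\le\Dc .
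\end{equation}
The inequality follows from Sard's theorem and B\'ezout's bound for the equations \(f(x)=z\), \(|x|^2=1\). We pass between \eqref{eq:area} and exact zeros by the next lemma.
\begin{lemma}\label{le:inv}
Let \(F\) map the unit ball of \(\R^n\) to \(\R^n\), with first and second derivatives bounded by \(\Lambda\ge1\). Let \(\sigma>0\) and \(0<\eps<1/4\).
\begin{enumerate}[label=\textup{(\alph*)}]
\item If \(s_{\min}(DF(0))\ge\sigma\), then \(F\) is injective on \(B(0,\sigma/2\Lambda)\). For \(\rho\le\sigma/2\Lambda\), the image of \(B(0,\rho)\) contains \(B(F(0),\sigma\rho/2)\).
\item If \(F(0)=0\) and \(s_{\min}(DF(0))\le\eps^{1/3}\), then \(|F|\le C\Lambda\eps\) on a cylinder of height \(\eps^{2/3}\) and radius \(\eps\).
\end{enumerate}
\end{lemma}
\begin{proof}
Part (a) is the quantitative inverse function theorem. For (b), place the axis along a least singular direction and apply Taylor's formula.
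\end{proof}

\subsection{Characteristic functions}
Let \(\xi\) be a coefficient and \(\xi'\) an independent copy. Choose \(R=R(\kappa)\) so that \(\E[(\xi-\xi')^2;|\xi|,|\xi'|\le R]\ge1\), and set
\[
 \|s\|_\xi^2=\E\bigl[|e^{is(\xi-\xi')}-1|^2;\ |\xi|,|\xi'|\le R\bigr].
\]
The function \(\|\cdot\|_\xi\) is even and subadditive. It is at most \(2|s|\) everywhere, and at least \(|s|/2\) for \(|s|\le c_0=1/(2R)\). Hence \(\{s:\|s\|_\xi\le\eta\}\) meets any interval of length \(c_0\) in a set of diameter at most \(4\eta\). If \(g\) is Gaussian with standard deviation \(\sigma\) and any mean, it follows that
\begin{equation}\label{eq:level}
 \PP(\|g\|_\xi\le\eta)\le C\eta(1+\sigma^{-1}).
\end{equation}
For the coefficient vector \(\xi_i\), put \(\varphi_i(\theta)=\E e^{i\sum_\alpha\theta_\alpha\xi_{i\alpha}}\) and \(\Delta_i(\theta)^2=\sum_\alpha\|\theta_\alpha\|^2_{\xi_{i\alpha}}\). Then \(\Delta_i\) is subadditive and \(\Delta_i(\theta)\le2|\theta|\). The identity
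\(|\E e^{(is-y)\xi}|^2=(\E e^{-y\xi})^2-\frac12\E[e^{-y(\xi+\xi')}|e^{is(\xi-\xi')}-1|^2]\) gives
\begin{equation}\label{eq:decay}
 |\varphi_i(\theta)|\le C\exp\bigl(-c\,\Delta_i(\operatorname{Re}\theta)^2\bigr)\qquad(|\operatorname{Im}\theta|\le C).
\end{equation}

We also need a small-ball bound. Let \(X_1,\dots,X_n\in\R^k\) be independent, where \(k\le2\). Suppose their characteristic functions have absolute integral at most \(C\) over the box \(|t_a|\le T_a/2\). By Esseen's inequality, the vector \((T_aX_{i,a})_a\) has length at most \(\lambda\ge1\) with probability at most \(C\lambda^k/\prod_aT_a\). The same bound follows for \(\E\exp(-\sum_aT_a^2X_{i,a}^2/\lambda^2)\). Markov's inequality then gives
\begin{equation}\label{eq:small}
 \PP\Bigl(\sum_{i,a}T_a^2X_{i,a}^2\le\lambda^2n\Bigr)\le\Bigl(C\lambda^k\Big/\prod_aT_a\Bigr)^n\qquad(\lambda\ge1).
\end{equation}

\subsection{Norms and compressible vectors}
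Assume here that \(d_i\le D\). Let \(\|f\|\) be the supremum of \(|(F_i(x_1,\dots,x_{d_i}))_i|\) over \(|x_l|\le1\), where \(F_i\) is the symmetric multilinear form of \(f_i\). A net of constant mesh gives
\begin{equation}\label{eq:norm}
 \PP(\|f\|>\lambda\sqrt n)\le e^{-c\lambda^2n}\qquad(\lambda\ge C).
\end{equation}
On bounded sets the first two derivatives of \(f\) are at most \(C\|f\|\).

Call \(x\in S^n\) \emph{compressible} if it is within \(\rho_0\) of a vector with at most \(\delta_0n\) nonzero coordinates. The Paley--Zygmund inequality and independence give \(\PP(|f(x)|\le c\sqrt n)\le e^{-cn}\) for each unit \(x\). The compressible vectors have a \(4\rho_0\)-net of size \(\exp(C\delta_0n\log(1/\delta_0\rho_0))\). Fix \(\rho_0\) small and then \(\delta_0\) small. These vectors then have \(\omega\)-measure at most \(e^{-cn}\), and \eqref{eq:norm} gives
\begin{equation}\label{eq:comp}
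 \PP\bigl(|f(x)|\ge c\sqrt n\text{ for all compressible }x\bigr)\ge1-e^{-cn}.
\end{equation}
An incompressible vector has at least \(cn\) coordinates with modulus in \([c/\sqrt n,C/\sqrt n]\) \cite[Lemma~3.4]{rv}.

\section{Flatness for one equation}
In this section we fix one coefficient vector \(\xi\) and drop its index. Let \(k\in\{1,2\}\), let \(w^1,\dots,w^k\) be real vectors of bounded length, and put \(X_a=\ip\xi{w^a}\). We assume that, for a large \(H\),
\begin{equation}\label{eq:hyp}
 \Delta(t\cdot w)\ge c\min(|t|,H)\quad(t\in\Tc),\qquad \Tc\subset\{t\in\R^k:|t|\le\exp(H^{3/2})\}.
\end{equation}
Let \(Z=\ip\xi z\) with \(|z|=1\). By \eqref{eq:decay} and subadditivity, \(|\varphi(t\cdot w+\tau z)|\le Ce^{-c\min(|t|,H)^2}\) for \(t\in\Tc\) and complex \(|\tau|\le1\). Cauchy's estimate in \(\tau\) gives
\begin{equation}\label{eq:basic}
 |\E e^{it\cdot X}|+|\E Z^2e^{it\cdot X}|\le Ce^{-c\min(|t|,H)^2}\qquad(t\in\Tc).
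\end{equation}
The right side has bounded integral over \(\Tc\).

\subsection{A sharp estimate}
\begin{lemma}\label{le:fine}
Assume \eqref{eq:hyp} with \(\Tc=[-1/\eps,1/\eps]^k\). Let \(Z_a=\ip\xi{z^a}\) for \(a\le k\). Suppose that the Gram matrix of the \(2k\) vectors \(w^a,z^a\) has spectrum in \([c,C]\), and that all their coordinates are at most \(\mu\) in modulus. Let \(p\) be the centered Gaussian density with this covariance. If \(\mu\) and \(1/H\) are small enough, then
\[
 \E\prod_aK_\eps(X_a)|Z_a|\le\int_{\R^k}p(0,z)\prod_a|z_a|\,dz+C(\mu^2+H^{-2}+\eps).
\]
For \(k=1\) the corresponding lower bound also holds.
\end{lemma}
\begin{proof}
Put \(\tau_0=c_1\min(\mu^{-1},H)\), with a small \(c_1\) chosen below. We may assume \(\tau_0\ge2\).

\step{1. Smooth the absolute value}
Let \(\chi\) be even, smooth, supported in \([-1,1]\) and equal to one near zero. Set \(\psi_0(z)=\pi^{-1}\int(1-\chi(\tau)\cos\tau z)\tau^{-2}d\tau\). Two integrations by parts give \(|\psi_0(z)-|z||\le C/(1+z^2)\). The convolution \(\varrho\) of \(K\) with \(1/(1+z^2)\) is integrable and at least \(c/(1+z^2)\). Thus \(\psi^\pm(z)=\tau_0^{-1}(\psi_0\pm C\varrho)(\tau_0z)\) satisfy
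\[
 \psi^-\le|z|\le\psi^+,\qquad\int(\psi^+-\psi^-)\le C\tau_0^{-2},
\]
and they have the form
\begin{equation}\label{eq:psi}
 \psi^\pm(z)=\psi^\pm(0)+\int_{-\tau_0}^{\tau_0}\frac{1-\cos\tau z}{\tau^2}\,m^\pm(\tau)\,d\tau,\qquad|\psi^\pm(0)|+|m^\pm|\le C.
\end{equation}
For Gaussian \(\xi\), the mean of \(\prod_aK_\eps(X_a)\psi^\pm(Z_a)\) is the stated integral up to \(O(\tau_0^{-2}+\eps)\).

\step{2. Compare the transforms}
Let \(\Phi(\tau)\) be the even part of \(\E[e^{i\tau\cdot Z}\prod_aK_\eps(X_a)]\), minus its Gaussian value. We claim that \(|\Phi(\tau)|\le C\tau_0^{-2}\) when \(|\operatorname{Re}\tau_a|\le\tau_0\) and \(|\operatorname{Im}\tau_a|\le1\). With \(\theta=t\cdot w+\tau\cdot z\), Fourier inversion gives
\[
 |\Phi(\tau)|\le C\int_\Tc\bigl|\varphi(\theta)+\varphi(-\theta)-2e^{-\sum\theta_\alpha^2/2}\bigr|\,dt .
\]
Choose \(C_1\) large and then \(c_1\) small. For \(|t|\ge C_1\tau_0\), subadditivity and \eqref{eq:hyp} give \(\Delta(\operatorname{Re}\theta)\ge c\min(|t|,H)\). By \eqref{eq:decay} this region contributes \(O(\tau_0^{-2})\).

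For \(|t|\le C_1\tau_0\) every \(|\theta_\alpha|\) is small. Hence \(\log\varphi(\theta)=-\frac12\sum\theta_\alpha^2+S(\theta)+O(\sum|\theta_\alpha|^4)\), where \(S\) is an odd cubic with \(|S|\le C\sum|\theta_\alpha|^3\). The term linear in \(S\) cancels. The integrand is therefore at most
\[
 Ce^{-c|\operatorname{Re}\theta|^2}\Bigl(\sum|\theta_\alpha|^4+|S|^2\Bigr)\le C\mu^2(1+|t|+|\tau|)^6e^{-c(|t|^2+|\operatorname{Re}\tau|^2)} .
\]
This proves the claim.

\step{3. Integrate}
By \eqref{eq:psi}, the difference of the two means of \(\prod_aK_\eps(X_a)\psi^\pm(Z_a)\) is an integral of symmetric second differences of \(\Phi\) against the weights \(\tau_a^{-2}\). By Cauchy's estimate, a second difference of step \(\tau_a\) supplies a factor \(C\min(1,\tau_a^2)\). The total is \(O(\tau_0^{-2})\).
\end{proof}

\subsection{A rough estimate}
The next lemma allows some large coordinates. It also allows \(Z\) to be strongly correlated with \(X\).
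\begin{lemma}\label{le:crude}
Assume \eqref{eq:hyp} with \(H\ge n^{1/4}\). Let \(\Hc\) be a set of indices \(\alpha\). Suppose the restrictions \(\bar w^a\) of the \(w^a\) to \(\Hc^c\) have coordinates \(O(n^{-1/2}\log n)\) and Gram matrix \(\Gamma\succeq cI\). Let \(z\) be a unit vector vanishing on \(\Hc\), and let \(V=1\) or \(V=\ip\xi z^2\). Then, uniformly as \(n\to\infty\),
\[
 (2\pi)^{-k/2}\int_\Tc|\E Ve^{it\cdot X}|\,dt\le(1+o(1))(\det\Gamma)^{-1/2}.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:basic} we may restrict to \(|t|\le\log n\). The coefficients in \(\Hc\) contribute a factor of modulus at most one, so we may replace \(X\) by \(\bar X=(\ip\xi{\bar w^a})_a\). Put \(b=(\ip{\bar w^a}z)_a\) and \(Z=\ip\xi z\).

Near zero, the logarithm of the characteristic function of a coefficient is \(-s^2/2+g(s)\) with \(|g'(s)|\le C|s|^2\). Every coordinate of \(t\cdot\bar w\) is \(O(n^{-1/2}\log^2n)\). For complex \(|\tau|\le c\) we obtain
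\[
 \E e^{it\cdot\bar X+i\tau Z}=e^{-t^\top\Gamma t/2-\tau\,t\cdot b}\,\E e^{i\tau Z}\,(1+O(n^{-0.4})).
\]
Setting \(\tau=0\) settles the case \(V=1\). Differentiating twice gives \(\E Z^2e^{it\cdot\bar X}=e^{-t^\top\Gamma t/2}(1-(t\cdot b)^2)+O(n^{-0.4})\). The normalized absolute integral of the main term is \((\det\Gamma)^{-1/2}\E|1-\lambda g^2|\), where \(g\sim N(0,1)\) and \(\lambda=b^\top\Gamma^{-1}b\le1\). The last mean is convex in \(\lambda\). It equals \(1\) at \(\lambda=0\) and \(4/\sqrt{2\pi e}<1\) at \(\lambda=1\).
\end{proof}

\section{Arithmetic structure}
In this section and the next, \(2\le d_i\le D\). A \emph{configuration} is one of the following.
\begin{enumerate}[label=(\Roman*)]
\item An incompressible unit vector \(x\). Put \(b=3/4\).
\item A pair of flat vectors with \(0\le\ip xy\le1/2\). Put \(b=3/4\).
\item A pair of flat vectors with \(\ip xy>1/2\) and \(|x-y|\ge n^{-4}\). Put \(b=1/4\).
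\end{enumerate}
In case (I) set \(k=1\), \(\eps=\eps_0\), \(\Tc=[-1/\eps,1/\eps]\) and \(\theta^d(t)=tw^d(x)\). For a pair set \(k=2\) and \(\eps=\eps_1\). Let \(r\) be the power of two with \(r\le|y-x|<2r\), let \(v=(y-x)/r\), and put
\[
 \theta^d(t)=t_1w^d(x)+t_2\,\frac{w^d(x+rv)-w^d(x)}r,\qquad\Tc=[-2/\eps,2/\eps]\times[-r/\eps,r/\eps].
\]
The two vectors here have bounded length and Gram determinant \((1-\ip xy^{2d})/r^2\ge1/2\). Hence \(|\theta^d(t)|\asymp|t|\) for \(1\le d\le D\). Put \(T_0=n^{b+0.15}\).
\begin{lemma}\label{le:low}
For every configuration and every \(i\),
\[
 \Delta_i(\theta^{d_i}(t))\ge c|t|\quad(|t|\le T_0),\qquad
 \sum_\beta\min\bigl(\theta_\beta^{d_i-1}(t)^2,n\bigr)\ge cT_0^2\quad(|t|\ge T_0).
\]
\end{lemma}
\begin{proof}
The second sum increases under dilation of \(t\), so in both assertions we may take \(|t|\le T_0\). It suffices to show that a fixed fraction of \(|\theta^d(t)|^2\) comes from coordinates at most \(c_0\), and a fixed fraction of \(|\theta^{d-1}(t)|^2\) from coordinates at most \(\sqrt n\).

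In case (I), use the multi-indices supported on the \(cn\) coordinates of size \(n^{-1/2}\). In case (II), use all of them. In both cases \(|\theta^j_\alpha(t)|\le Cn^{0.9}(n^{-1/2}\log n)^j\), which suffices for \(j=d\ge2\) and for \(j=d-1\ge1\). In case (III), \(|\theta_\alpha^d(t)|\le Cn^{0.4}n^{-1/2}\log n\) and \(|\theta^{d-1}(t)|\le Cn^{0.4}\).
\end{proof}
Call \(t\in\Tc\) a \emph{resonance} if \(|t|\ge T_0\) and \(\Delta_i(\theta^{d_i}(t))\le n^b\) for some \(i\). A configuration without resonances satisfies \eqref{eq:hyp} with \(H=n^b\) for every equation. Let \(\Gc\) be the set of incompressible vectors without resonances.
\begin{proposition}\label{pr:arith}
We have \(\omega(\Gc^c)\le e^{-cn}\). There is an event \(\Ac\) with \(\PP(\Ac^c)\le n^{-n/60}\) on which \(\|f\|\le\sqrt n\log n\) and the following holds. If each point of a configuration satisfies \(|f|\le\eps n^{1/2+\gamma}\), then the configuration has no resonance.
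\end{proposition}
\begin{proof}
Fix the type, the value of \(r\), and a dyadic \(T\). There are at most \(n^2\) relevant choices. Let \(\mathcal S\) consist of the configurations whose shortest resonance has length in \([T,2T)\). Put \(T_1=T\). For pairs put \(T_2=\min(T,r/\eps)\) and use the coordinates \((x,v)\). For type (I), omit \(v\) and \(T_2\) throughout.

\step{1. Perturb a resonant configuration}
Move \(x\) by at most \(1/T_1\) and \(v\) by at most \(1/T_2\) in \(\R^{n+1}\). Round the shortest resonance to an integer point \(t\). The vectors \(\theta^d\) and \(\theta^{d-1}\) change by \(O(1)\) in norm. So for some \(i\), with \(d=d_i\) and \(a=\theta^{d-1}(t)\), the perturbed data satisfy
\[
 \Delta_i(\theta^d(t))\le2n^b,\qquad\sum_\beta\min(a_\beta^2,n)\ge cn^{2b+0.3}.
\]
Each \(\alpha\) has at most \(d\) representations as \(\beta+e_j\). Consequently some \(\beta\) satisfies
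\begin{equation}\label{eq:slice}
 \sum_{j\notin\operatorname{supp}\beta}\|\theta^d_{\beta+e_j}(t)\|^2<n^{-0.2}\min(a_\beta^2,n),
\end{equation}
where each seminorm is that of the corresponding coefficient.

\step{2. Bound the volume}
Fix \(i,t,\beta,v\) and the coordinates of \(x\) in \(\operatorname{supp}\beta\). For the other indices,
\[
 \theta^d_{\beta+e_j}(t)=\sqrt d\,\bigl(a_\beta x_j+t_2w_\beta^{d-1}(x+rv)\,v_j\bigr),
\]
and only \(x_j\) is free in this expression. Under \eqref{eq:slice}, at least half of these coordinates have seminorm at most \(2n^{-0.1}\min(|a_\beta|/\sqrt n,1)\). If the \(x_j\) are independent \(N(0,1/n)\), each such event has probability at most \(Cn^{-0.1}\) by \eqref{eq:level}. So \eqref{eq:slice} has Gaussian probability at most \(C^nn^{-n/20}\).

On bounded balls, Lebesgue measure normalized by the volume of the unit ball is at most \(C^n\) times this Gaussian measure. There are at most \(\exp(3n\sqrt{\log n})\) choices of \((i,t,\beta)\). Thus the perturbed configurations have normalized volume at most \(n^{-n/25}\). By packing, \(\mathcal S\) contains a net with meshes \(1/T_1\) and \(1/T_2\) and cardinality at most
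\begin{equation}\label{eq:net}
 (T_1T_2)^{n+1}n^{-n/30}.
\end{equation}
For type (I), each net point accounts for \(\omega\)-measure at most \((C/T)^n\). This proves the first assertion.

\step{3. Take a union bound}
Suppose \(\|f\|\le\sqrt n\log n\), and suppose a member of \(\mathcal S\) satisfies the stated bound on \(|f|\). Since \(T_1\le C/\eps\) and \(T_2\le\min(T_1,r/\eps)\), a neighboring net point satisfies
\[
 T_1|f(x)|+T_2\,|f(x+rv)-f(x)|/r\le Cn^{1/2+\gamma}.
\]
The net point has no resonance in the box \(|t_a|\le T_a/2\), which lies in \(\Tc\). By \eqref{eq:basic} and \eqref{eq:small}, the displayed event has probability at most \((Cn^{2\gamma}/T_1T_2)^n\). Multiplying by \eqref{eq:net} gives at most \(n^{-n/50}\). Sum over the initial choices and apply \eqref{eq:norm}.
\end{proof}

\section{Comparison of the Jacobians}
For \(n-1\) rows in an \(n\)-dimensional space, let \(\cof\) be their cofactor vector. Appending a row \(Y\) gives a determinant of modulus \(|\ip Y\cof|\). We use two consequences.

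First, suppose \(m\) of the \(n-1\) rows are independent standard Gaussians, and the others are fixed and linearly independent. Up to sign, \(\cof\) is then its length times an independent uniform unit vector \(u\) in a fixed space of dimension \(m+1\). In particular, for \(|y|\le1\),
\begin{equation}\label{eq:unif}
 \E\ip uy^2\le\frac1{m+1},\qquad\E\|u\|_\infty^2\le\frac{C\log n}{m+1}.
\end{equation}
Second, suppose finite measures \(\nu_i\) satisfy \(\int\ip Yu^2d\nu_i\le\lambda_iu^\top\Sigma u\) for all \(u\). Replacing the rows one at a time by Gaussians of covariance \(\lambda_i\Sigma\) gives
\begin{equation}\label{eq:square}
 \int(\det Y)^2\prod_id\nu_i\le n!\,\det\Sigma\prod_i\lambda_i .
\end{equation}

\subsection{One point}
For fixed \(x\), let \(\nu_i\) be the law of \(Y_i(x)\) weighted by \(\sqrt{2\pi}K_\eps(f_i(x))\). Independence gives \(M_n\E R_\eps(x)=\int|\det Y|\prod_id\nu_i\).
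\begin{proposition}\label{pr:one}
Let \(\eps\in\{\eps_0,\eps_1\}\). Then \(\int_\Gc\E R_\eps\,d\omega\le1+Cn^{-1/2}\). For flat \(x\in\Gc\) we have \(\E R_\eps(x)=1+O(n^{-1/2})\). For such \(x\), the cofactor vector of the rows other than the \(i\)-th satisfies
\begin{equation}\label{eq:cof}
 \int|\cof|\prod_{j\ne i}d\nu_j\le CM_n .
\end{equation}
\end{proposition}
\begin{proof}
\step{Small coordinates}
Let \(x\in\Gc\) and \(\sigma=\|x\|_\infty\le a\), where \(a\) is a small constant. For a unit \(u\perp x\), the orthonormal vectors \(w^d(x)\) and \(z^d_u(x)\) have coordinates \(O(\sigma^2+\sigma\|u\|_\infty)\). Lemma~\ref{le:fine} gives
\[
 \int|\ip Yu|\,d\nu_i=\sqrt{2/\pi}\,\bigl(1+O(\sigma^4+\sigma^2\|u\|_\infty^2+n^{-3/2})\bigr).
\]
The left side is twice the support function of the zonoid of \(\nu_i\). The main term is its value for a standard Gaussian row.

Let \(P_m\) be the integral of \(|\det|\) after \(m\) rows have been made Gaussian. Thus \(P_0=M_n\E R_\eps(x)\) and \(P_n=M_n\). By \eqref{eq:unif},
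\[
 P_m=P_{m+1}\Bigl(1+O\Bigl(\sigma^4+\frac{\sigma^2\log n}{m+1}+n^{-3/2}\Bigr)\Bigr).
\]
Each relative error is also at most \(1/2\) when \(a\) is small. Hence, for every \(m\),
\[
 P_m=M_n\exp\bigl(O(n\sigma^4+\sigma^2\log^2n+n^{-1/2})\bigr).
\]
For flat \(x\), the case \(m=0\) gives the asserted mean and the case \(m=1\) gives \eqref{eq:cof}. Also \(\omega(\|x\|_\infty>\sigma)\le2(n+1)e^{-n\sigma^2/2}\). For small \(a\), the vectors with \(n^{-1/2}\log n<\sigma\le a\) therefore contribute \(O(n^{-1})\) to the integral.

\step{Large coordinates}
Now let \(x\in\Gc\) and \(\|x\|_\infty>a\). Put \(A=\{j:|x_j|>n^{-1/2}\log n\}\) and \(q=\sum_{j\in A}x_j^2\). Then \(|A|\le n/\log^2n\) and \(a^2\le q\le1-\rho_0^2\). Apply Lemma~\ref{le:crude}, with \(\Hc\) the multi-indices supported in \(A\), so that \(\Gamma=1-q^{d_i}\ge1-q^2\). With \(\lambda=(1+o(1))(1-q^2)^{-1/2}\), it shows that \(\nu_i\) has mass at most \(\lambda\), and that \(\int\ip Yu^2d\nu_i\le\lambda|u|^2\) for \(u\perp x\) vanishing on \(A\). For all other \(u\), \eqref{eq:basic} gives the bound \(C|u|^2\).

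So \eqref{eq:square} applies with \(\lambda_i=\lambda\) and a matrix \(\Sigma\) equal to \(1+1/\log n\) on the first subspace and to \(C\log n\) on its orthogonal complement. That complement has dimension at most \(|A|\), so \(\det\Sigma=e^{o(n)}\). Cauchy--Schwarz gives \(\E R_\eps(x)\le e^{o(n)}(1-q^2)^{-n/2}\).

There are \(e^{o(n)}\) choices of \(A\). For each, the beta distribution of \(\sum_{j\in A}x_j^2\) gives measure at most \(e^{o(n)}(1-q)^{n/2}\) to values at least \(q\). Summing over intervals of \(q\) of length \(1/n\) bounds the whole contribution by \(e^{o(n)}(1+a^2)^{-n/2}\).
\end{proof}

\subsection{Two points}
Let \(\mathcal P\) be the set of pairs of type (II) or (III) without resonances.
\begin{proposition}\label{pr:two}
For \(\eps=\eps_1\),
\[
 2\iint_{\mathcal P}\E[R_\eps(x)R_\eps(y)]\,d\omega(x)\,d\omega(y)\le1+Cn^{-1/4}.
\]
\end{proposition}
\begin{proof}
Fix \((x,y)\in\mathcal P\) and put \(s=\ip xy\). Under \(\omega\otimes\omega\) this variable has density at most \(C\sqrt n(1-s^2)^{(n-2)/2}\). Let \(\nu_i\) now be the law of \((Y_i,Y_i')=(Y_i(x),Y_i(y))\) weighted by \(2\pi K_\eps(f_i(x))K_\eps(f_i(y))\). Frequencies \(t_1',t_2'\in[-1/\eps,1/\eps]\) for the two kernels correspond to \(t=(t_1'+t_2',rt_2')\in\Tc\). Fix a small constant \(s_0\).

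\step{1. Correlated pairs}
Let \(s>s_0\). Lemma~\ref{le:crude} applies with \(\Hc=\varnothing\). The change of frequency variables has Jacobian \(r\), and \(r^2\det\Gamma=1-s^{2d_i}\ge1-s^4\). Thus both \(\int\ip{Y_i}u^2d\nu_i\) and \(\int\ip{Y_i'}u^2d\nu_i\) are at most \((1+o(1))(1-s^4)^{-1/2}|u|^2\). Use \(2|\det Y\det Y'|\le(\det Y)^2+(\det Y')^2\) and \eqref{eq:square} to get
\[
 \E[R_\eps(x)R_\eps(y)]\le e^{o(n)}(1-s^4)^{-n/2}.
\]
Since \(1-s^2\ge n^{-8}/2\), these pairs contribute at most \(e^{o(n)}(1+s_0^2)^{-n/2}\).

\step{2. One equation at a nearly orthogonal pair}
Let \(s\le s_0\), so that \(r=1\). For unit \(u\perp x\) and \(u'\perp y\), put \(\chi=|\ip uy\ip{u'}x|\). We claim that
\begin{equation}\label{eq:pairrow}
 \int|\ip Yu\ip{Y'}{u'}|\,d\nu_i\le\frac2\pi\bigl(1+Ce(u,u')+C\chi^2\bigr),
\end{equation}
where
\[
 e(u,u')=s^4+n^{-3/2}+s^2\bigl(\ip uy^2+\ip{u'}x^2+\ip u{u'}^2\bigr)+\frac{\log^2n}n\bigl(\|u\|_\infty^2+\|u'\|_\infty^2\bigr).
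\]
If \(\chi>s_0\), this follows from \eqref{eq:basic} and Cauchy--Schwarz. Otherwise \eqref{eq:cov} shows that the four vectors are nearly orthonormal, and Lemma~\ref{le:fine} applies. Its Gaussian integral is a smooth function of the block of covariances between the two points. The function is even, as one sees by changing the signs of both variables at \(y\). It therefore differs from its value at zero by at most a constant times the squared norm of that block. Now \eqref{eq:cov} gives \eqref{eq:pairrow}.

\step{3. A bound within a constant}
Replace the pairs \((Y_i,Y_i')\) one at a time by pairs of \emph{independent} standard Gaussians. Let \(Q_m\) be the integral of \(|\det Y\det Y'|\) after \(m\) replacements, so \(Q_n=M_n^2\). At the next replacement the two normal directions are conditionally independent, and \eqref{eq:unif} applies to each. Hence
\begin{equation}\label{eq:rec}
 Q_m\le\Bigl(1+e_m+\frac C{(m+1)^2}\Bigr)Q_{m+1},\qquad e_m=C\Bigl(s^4+n^{-3/2}+\frac{s^2+n^{-1}\log^3n}{m+1}\Bigr).
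\end{equation}
Put \(B=\exp\sum_me_m\le\exp(C(ns^4+s^2\log n+n^{-1/2}))\). We obtain \(Q_m\le CBM_n^2\).

\step{4. Remove the constant}
Let \(\hat y\) be the projection of \(y\) onto \(x^\perp\). Since \(\chi^2\le|\ip u{\hat y}|\), the term \(\chi^2\) contributes to \(Q_m\) at most \(C\) times the integral of \(|\ip\cof{\hat y}|\,|\cof'|\). Up to a constant, this is an integral of two determinants in which one row of the first matrix is \(\hat y\) and the corresponding row of the second is Gaussian.

The argument of Step 3 applies to this integral, with the row \(\hat y\) kept fixed throughout. The fully Gaussian value is \(|\hat y|M_{n-1}M_n\le Cn^{-1/2}M_n^2\). Therefore
\[
 Q_m\le(1+e_m)Q_{m+1}+CBn^{-1/2}M_n^2 .
\]
Use this for \(m<n^{1/4}\) and \eqref{eq:rec} for the other \(m\). It follows that
\[
 \E[R_\eps(x)R_\eps(y)]=Q_0/M_n^2\le(1+Cn^{-1/4})B^2.
\]
For small \(s_0\), the integral of \(B^2\) over the pairs with \(|s|\le s_0\) is at most \(1+Cn^{-1/2}\). The restriction to \(s\ge0\) halves it.
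\end{proof}

\section{Proof of the theorems}
\subsection{Proof of Theorem~\ref{th:dim}}
Let \(\Ec_0\) be the intersection of \(\Ac\) with the event in \eqref{eq:comp}. On \(\Ec_0\), every \(x\) with \(|f(x)|\le\eps_0n^{1/2+\gamma}\) belongs to \(\Gc\). We apply Lemma~\ref{le:inv} in normal coordinates, with \(\Lambda=C\sqrt n\log n\le n\).

\step{All zeros are simple}
Suppose that \(\Ec_0\) holds and that some zero has \(s_{\min}(Df)\le\eps_0^{1/3}\). By Lemma~\ref{le:inv}(b), the set
\[
 \{x\in\Gc:|f(x)|\le C\eps_0\sqrt n\log n\}
\]
has \(\omega\)-measure at least \(c^n\eps_0^{n-1/3}\). By \eqref{eq:small}, its expected measure is at most \((C\eps_0\log n)^n\). The probability of this situation is thus at most \((C\log n)^n\eps_0^{1/3}\le e^{-n}\). Remove it from \(\Ec_0\), and call the remaining event \(\Ec\).

\step{The upper bound}
On \(\Ec\), Lemma~\ref{le:inv}(a) gives disjoint neighborhoods of the zeros, each mapped onto a set containing \(\{|z|\le C\eps_0\sqrt n\}\). The preimages of this ball lie in \(\Gc\). By Chebyshev's inequality the ball has mass at least \(1-C/n\) under \(\prod_iK_{\eps_0}(z_i)\). Hence \((1-C/n)\Nc\le\Nc_{\eps_0}(\Gc)\) by \eqref{eq:area}, and Proposition~\ref{pr:one} gives
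\begin{equation}\label{eq:upper}
 \E[\Nc\ind_\Ec]\le(1+Cn^{-1/2})\sqrt\Dc .
\end{equation}

\step{A smaller count}
Let \(W\) be the random set of flat \(x\in\Gc\) such that \(s_{\min}(Y(x))\ge n^{-2}\) and \(|f_i(x)|\le\eps_1n^\gamma\) for all \(i\). Put \(\Nc^*=\Nc_{\eps_1}(W)\). The set \(W\) is symmetric under \(x\mapsto-x\).

On \(\Ac\), each \(x\in W\) is within \(n^{-16}\) of a zero, and \(f\) is injective within distance \(n^{-4}\) of \(x\). Such a neighborhood contributes at most \(1/2\) to \eqref{eq:area}. Since there are \(2\Nc\) zeros on the sphere, \(\Nc^*\le\Nc\) on \(\Ac\).

We next estimate the mean lost by the two random restrictions in \(W\). If \(s_{\min}(Y)<n^{-2}\), some row is within \(n^{-3/2}\) of the span of the others. Then \(|\det Y|\le n^{-3/2}|\cof|\) for the cofactor vector of those other rows. If \(|f_i(x)|>\eps_1n^\gamma\), then \(K_{\eps_1}(f_i(x))\le n^{-2}\), because \(K\) is a Schwartz function. Apply \eqref{eq:cof} and sum over \(i\). The two cases reduce \(\E R_{\eps_1}(x)\) by \(O(n^{-1/2})\) in total. Flat vectors in \(\Gc\) have measure at least \(1-1/n\), so
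\begin{equation}\label{eq:mean}
 \E\Nc^*=(1+O(n^{-1/2}))\sqrt\Dc .
\end{equation}

\step{Concentration}
Write \((\Nc^*)^2\) as an integral over \(W\times W\), and work on \(\Ac\). By injectivity, the pairs with \(y\) within \(n^{-4}\) of \(\pm x\) contribute at most \(\Nc^*\). Every other pair with \(\ip xy\ge0\) belongs to \(\mathcal P\), by Proposition~\ref{pr:arith}. Pairs with \(\ip xy<0\) contribute equally. Off \(\Ac\) we use \(\Nc^*\le\Dc\). Proposition~\ref{pr:two} now gives
\[
 \E(\Nc^*)^2\le\Dc^2n^{-n/60}+\E\Nc^*+(1+Cn^{-1/4})\Dc .
\]
Since \(2^n\le\Dc\le D^n\), this and \eqref{eq:mean} yield \(\E|\Nc^*-\sqrt\Dc|\le Cn^{-1/8}\sqrt\Dc\). Cauchy--Schwarz also gives \(\E[\Nc^*\ind_{\Ec^c}]\le e^{-cn}\sqrt\Dc\). On \(\Ec\) the difference \(\Nc-\Nc^*\) is nonnegative, and by \eqref{eq:upper} and \eqref{eq:mean} it contributes at most \(Cn^{-1/2}\sqrt\Dc\) to the mean. This proves the theorem.

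\subsection{Proof of Theorem~\ref{th:deg}}\label{sec:deg}
Now \(n\) is fixed. We use normal coordinates dilated by \(\sqrt d\). In these coordinates every derivative of the kernel \(\ip xy^d\) is bounded on bounded sets, uniformly in \(d\). By Sobolev's inequality, every moment of the \(C^3\) norm of \(f\) on a ball of fixed radius is bounded. Put \(V(x)=d(1-\|x\|_\infty^2)\). The function \(\sqrt V\) is Lipschitz in the dilated metric.

\step{1. Flatness without arithmetic}
The numbers \(w_\alpha^d(x)^2\) are multinomial probabilities with parameters \(p_j=x_j^2\). Let \(l\) and \(j\) index the largest and second largest \(p\)'s, so that \(dp_j\asymp V\), and assume that \(V\) is large. The binomial law of \(\alpha_j\) gives \(|w_\alpha^d|\le CV^{-1/4}\). Interpolating with the bound on second derivatives gives \(|z^d_{u,\alpha}|\le CV^{-1/8}\) for unit \(u\perp x\).

We claim that \eqref{eq:hyp} holds with \(H=cV^{1/8}\) for \(|t|\le\exp(CV^{1/8})\). If every \(|tw^d_\alpha|\le c_0\), then \(\Delta\ge|t|/2\). Otherwise start at a mode \(\alpha\), which satisfies \(\alpha=dp+O(1)\), and move along \(\alpha+q(e_j-e_l)\) for \(0\le q\le V^{3/4}\). Successive probabilities have ratio
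\[
 \frac{(\alpha_l-q)p_j}{(\alpha_j+q+1)p_l},
\]
whose logarithm lies between \(-C(q+1)/V\) and \((C-cq)/V\). So \(\log|w^d|\) drops by at least \(cV^{1/2}\) along this path, in steps of size \(O(V^{-1/4})\). At least \(cV^{1/4}\) coordinates of \(tw^d\) therefore have modulus in \([c_0/3,c_0]\). This proves the claim.

Lemma~\ref{le:fine}, followed by the replacement of all \(n\) rows by Gaussians, now gives
\begin{equation}\label{eq:degmean}
 \E R_\eps(x)=1+O(V^{-1/4}+\eps)\qquad(\eps\ge\exp(-CV^{1/8})).
\end{equation}

\step{2. The upper bound away from coordinate points}
Cover the sphere by caps \(Q\) of dilated radius one, with bounded overlap. Let \(V_Q\) be the minimum of \(\sqrt d\) and the value of \(V\) at the center, and put \(\eps_Q=\exp(-V_Q^{1/8})\). For \(1\le L<\sqrt d\) there are \(O(L^{n/2})\) caps with \(V_Q\le L\). In all there are \(O(d^{n/2})\) caps.

Let \(V_Q\) be large. The \(C^2\) norm of \(f\) on \(3Q\) is at most \(V_Q\), except with probability \(O(V_Q^{-2n-2})\). On this event, Lemma~\ref{le:inv}(b) and \eqref{eq:small} bound the probability of a zero in \(Q\) with \(s_{\min}(Y)\le\eps_Q^{1/3}\) by \(CV_Q^n\eps_Q^{1/3}\). Summed over the caps with \(V_Q\ge L\), these probabilities are at most \(C/L\) for large \(d\).

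Outside these exceptional events we count zeros by Lemma~\ref{le:inv}(a), using the ball \(|z|\le\eps_Q^{0.9}\) in \eqref{eq:area}. By \eqref{eq:degmean}, each cap with \(L\le V_Q<\sqrt d\) contributes \(O(1)\) in mean, for a total of \(O(d^{n/4})\). The caps with \(V_Q=\sqrt d\) share one value of \(\eps_Q\). A single integral over the union of their doubles bounds their mean contribution by \((1+o(1))d^{n/2}\).

\step{3. The coordinate points}
The remaining caps lie within a bounded dilated distance of the points \(\pm e_j\). Consider the chart \(x=(1,\zeta/\sqrt d)\), and index the coefficients by the exponents of \(\zeta\), using the same variables for all \(d\). Almost surely, \(f_i\) converges locally uniformly on \(\mathbb C^n\) to the entire function
\[
 F_i(\zeta)=\sum_\alpha\xi_{i\alpha}\zeta^\alpha/\sqrt{\alpha!}.
\]
For fixed \(\zeta\ne0\), this series contains infinitely many nonzero multiples of independent copies of one nondegenerate variable. By L\'evy's theorem its law has no atoms. Given \(F_1,\dots,F_{i-1}\), the function \(F_i\) therefore almost surely does not vanish identically on any of the countably many positive-dimensional components of their zero set. So the zeros of \((F_1,\dots,F_n)\) are isolated. By Rouch\'e's theorem, the number of zeros of \(f\) in a fixed ball of this chart is bounded for large \(d\), almost surely. For fixed \(L\), the remaining caps thus contain a tight number of zeros.

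\step{4. The lower bound}
Let \(N(x)\) count the zeros within dilated distance one of \(x\). Fix two points \(x\ne\pm y\), neither of them a coordinate point. By Step~1 and Lindeberg's theorem, the dilated systems at \(x\) and \(y\) converge jointly in law, locally in \(C^1\), to two independent copies of a Gaussian system. Its components are independent, with covariance \(e^{-|\zeta-\zeta'|^2/2}\).

Almost surely, the zeros of this system are simple and avoid the unit sphere. Their intensity is \((2\pi)^{-n/2}M_n=2/|S^n|\) by the Kac--Rice formula \cite{aw}. Let \(N_\infty\) be their number in the unit ball \(B^n\). For every \(M\), bounded convergence for the first two moments gives
\[
 \int\min(N(x),M)\,d\omega(x)\longrightarrow\E\min(N_\infty,M)\quad\text{in }L^2 .
\]
On the other hand, \(\int N\,d\omega=(1+o(1))\,2\Nc\,|B^n|\,d^{-n/2}/|S^n|\). Letting \(M\to\infty\) shows that \(\PP(\Nc\le(1-\eta)d^{n/2})\to0\) for every \(\eta>0\).

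By Steps 2 and 3, outside an event of probability \(C/L\) the count \(\Nc\) is at most a tight variable plus a nonnegative variable of mean at most \((1+o(1))d^{n/2}\). Together with the lower bound and Markov's inequality, this gives \(\limsup_d\PP(\Nc\ge(1+\eta)d^{n/2})\le C_\eta/L\). Let \(L\to\infty\) to finish the proof.

\end{document}
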